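\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\ol}{\overline}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
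\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Lie}{Lie}

\title{The Jacobian Criterion for Arbitrary Smooth Artin Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.} Hamann extended the Jacobian criterion of Fargues--Scholze to quotients of smooth quasi-projective schemes over the Fargues--Fontaine curve by linear algebraic groups. We prove the criterion for every smooth Artin stack over the adic curve. The stack need not be algebraic or a global quotient, and its stabilizers need not be affine. For sections over the algebraic curve, we show that the criterion holds whenever the diagonal is quasi-affine, and that it fails for the classifying stack of a certain N\'eron model.

\tableofcontents

\section*{Notation and Conventions}
\begin{enumerate}
\item $E$ is a non-archimedean local field with uniformizer $\pi$ and residue field $\bb F_q$ of characteristic $p$. We fix a prime $\ell\neq p$ and put $\Lambda=\bb F_\ell$.
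\item $\Perf$ is the category of affinoid perfectoid spaces over $\bb F_q$, and $\Perf_S$ is its slice over $S$. A geometric point is a space $\Spa(F,F^+)$ with $F$ algebraically closed.
\item $X_S$ is the \emph{adic} Fargues--Fontaine curve and $X_S^{\alg}$ is the algebraic one. We write $X_F$ when $S=\Spa(F,\cO_F)$.
\item A vector bundle on $X_S$ is \emph{positive} if all its slopes at all geometric points are $>0$. This is an open condition on $S$ \cite[Theorem II.2.19]{FS}. A coherent sheaf on $X_F$ is positive if its torsion-free quotient is positive or zero.
\item As in \cite{Ham}, an Artin stack over a scheme is locally of finite presentation and has quasi-compact separated diagonal.
\item $\bb B^n_W$ is the closed unit ball over an adic space $W$. For any set $J$, we write $\bb D^J_S$ for the closed perfectoid unit ball over $S$ with coordinates indexed by $J$.
\item Artin $v$-stacks, cohomological smoothness and $\ell$-dimension are as in \cite[\S IV.1]{FS}.
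\end{enumerate}

\section{Introduction}
Deformation theory predicts that the space of sections of a smooth stack over a curve is smooth wherever the obstructions vanish. Over the Fargues--Fontaine curve these spaces are $v$-stacks. They carry no infinitesimal structure, so the prediction has to be proved by other means.

\begin{definition}
Let $S\in\Perf$. For a stack $\cZ$ over $X_S$, let $\cM_\cZ$ send $T\in\Perf_S$ to the groupoid of maps $X_T\to\cZ$ over $X_S$. For an Artin stack $\cZ$ over $X_S^{\alg}$, define $\cM_\cZ^{\alg}$ in the same way using $X_T^{\alg}$.
\end{definition}

If $\cZ$ is smooth, its tangent complex $T_\cZ$ relative to the curve lives in degrees $-1$ and $0$. The expected smooth locus and dimension were identified in \cite{Ham}.

\begin{definition}
Let $\cM_\cZ^{\sm}\subset\cM_\cZ$ consist of the sections $s$ for which $H^0(s^*T_\cZ)$ is positive at every geometric point, and likewise for $\cM_\cZ^{\alg}$. For a section $s$ over a geometric point, put
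\[ \chi(s)=\deg H^0(s^*T_\cZ)-\deg H^{-1}(s^*T_\cZ). \]
\end{definition}

Fargues and Scholze proved that $\cM_\cZ^{\sm}$ is cohomologically smooth when $\cZ$ is a smooth quasi-projective space \cite[Theorem IV.4.2]{FS}. The most general result for stacks that we know of is due to Hamann.

\begin{theorem}[{\cite[Theorem 1.8]{Ham}}]\label{thm:hamann}
Let $E=\bb Q_p$ and $\cZ=[Z/H]$, with $Z$ smooth quasi-projective over $X_S^{\alg}$ and $H$ a linear algebraic group over $\bb Q_p$. Then $\cM^{\alg}_\cZ$ is an Artin $v$-stack, and $\cM_\cZ^{\alg,\sm}$ is open in it and cohomologically smooth over $S$ of $\ell$-dimension $\chi$.
\end{theorem}

His proof pulls back charts of $\mathrm{Bun}_{\GL_n}$, and so depends on the quotient presentation. In the introduction of \cite{Ham} he raises the case of general smooth Artin stacks, and in Remark 1.9 there he suggests an adic version. Our main theorem settles both. Smooth adic Artin stacks are defined in \S\ref{subsec:defs}. They include the analytification $\cZ^{\an}$ of every smooth Artin stack $\cZ$ over $X_S^{\alg}$.

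\begin{theorem}\label{thm:main}
Let $S\in\Perf$ and let $\cZ$ be any smooth adic Artin stack over $X_S$. Then $\cM_\cZ$ is an Artin $v$-stack, $\cM_\cZ^{\sm}$ is an open substack, and $\cM_\cZ^{\sm}\to S$ is cohomologically smooth. Its $\ell$-dimension at a geometric point $s$ is $\chi(s)$.
\end{theorem}

In this generality the adic curve cannot be replaced by the algebraic one.

\begin{theorem}\label{thm:alg}
\begin{enumerate}
\item Let $\cZ$ be a smooth Artin stack over $X_S^{\alg}$ with quasi-affine diagonal. Then $\cM_\cZ^{\alg}\simeq\cM_{\cZ^{\an}}$, so the conclusions of Theorem \ref{thm:main} hold for $\cM_\cZ^{\alg}$.
\item For $E=\bb Q_p$ there is a smooth separated group scheme $\mc G$ of finite type over $X_F^{\alg}$ such that these conclusions fail for $\cM^{\alg}_{B\mc G}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The stacks in Theorem \ref{thm:hamann} have affine diagonal, so (1) contains that theorem. It also covers all smooth algebraic spaces and Deligne--Mumford stacks, subject to our convention on diagonals. We do not decide whether (1) extends to all stacks with affine stabilizers.
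\end{remark}

\begin{remark}
No stackification is involved in Theorem \ref{thm:main}: the $v$-descent of $\cM_\cZ$ is part of the assertion.
\end{remark}

The proof constructs an atlas around one section at a time. Given $s\colon X_F\to\cZ$, we glue balls to obtain a smooth map $Y\to\cZ$ from an adic space, together with a lift of $s$ along which $T_{Y/\cZ}$ is positive. These spaces take over the role of the Grassmannians in \cite{Ham}. They need not be quasi-projective, so \cite[Theorem IV.4.2]{FS} does not apply to them. We therefore study directly the spaces obtained by perturbing the transition matrix of a vector bundle by a small power series. Here we follow the plan of \cite[\S IV.4]{FS}: formal smoothness, then local acyclicity, then deformation to the normal cone. In place of their projective embedding we use a cover with contractible fibers by a Zariski closed subspace of an infinite-dimensional ball.

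As an application, the stack of torsors under any smooth separated analytic group over $X_S$ is a cohomologically smooth Artin $v$-stack.

In \S2 we define adic Artin stacks and construct charts along sections. In \S3 we treat the perturbed Banach--Colmez spaces. In \S4 we prove Theorem \ref{thm:main} and give applications, and in \S5 we prove Theorem \ref{thm:alg}.

\section{Adic Artin Stacks and their Charts}
\subsection{Definitions and the Tangent Complex}\label{subsec:defs}
In this section adic spaces are sousperfectoid over $E$, and their smooth maps are as in \cite[\S IV.4.1]{FS}. Sheaves and stacks over $W$ are taken on the category of such spaces over $W$ with the \'etale topology, and surjectivity refers to this topology. We call a map of sheaves \emph{\'etale} if its base changes to adic spaces are separated \'etale maps of adic spaces. The latter satisfy $v$-descent \cite[Proposition 9.7, Lemma 15.6]{Ecod}, so the condition is \'etale local on the target.

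\begin{definition}
\begin{enumerate}
\item A \emph{smooth space} over $W$ is a sheaf admitting an \'etale surjection from an adic space smooth over $W$. A map of stacks is \emph{smooth} if its base changes to adic spaces are smooth spaces.
\item A sheaf $P$ over $W$ is \emph{separated} if the equalizer of any $a,b\in P(V)$ is the subfunctor of $V$ defined by a closed generalizing subset of $|V|$.
\item A \emph{smooth adic Artin stack} over $W$ is a stack with separated Isom sheaves which admits a smooth surjection from an adic space smooth over $W$.
\end{enumerate}
\end{definition}

Smoothness is stable under composition and base change, and is \'etale local on the source and the target. A smooth space $P$ has a tangent bundle by descent. A map to $P$ from a smooth affinoid is \'etale if its differential is invertible \cite[\S IV.4.1]{FS}.

If $\cZ$ is as in (3) and $Y\to\cZ$ is smooth with $Y$ separated, then every $Y\times_\cZ V$ is a separated smooth space. Indeed, two of its sections have the same image in $Y$ on a closed generalizing subset. On a perfectoid cover of this subset they differ by a section of an Isom sheaf, and the closed locus where that section is trivial descends.

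\begin{example}
For an Artin stack $\cZ$ over $X_S^{\alg}$, let $\cZ^{\an}$ be the \'etale stackification of $\Spa(A,A^+)\mapsto\cZ(\Spec A)$. This construction commutes with fiber products. It takes smooth affine schemes to smooth adic spaces, separated \'etale maps to \'etale maps, and smooth surjections to surjections. Since the rings $A$ are reduced, it also preserves separatedness. Hence $\cZ^{\an}$ is a smooth adic Artin stack if $\cZ$ is smooth.
\end{example}

A map $s\colon V\to\cZ$ lifts \'etale locally to some $\tilde s\colon V\to Y$, where $Y$ is a smooth space and $Y\to\cZ$ is smooth. We define $H^{-1}(s^*T_\cZ)$ and $H^0(s^*T_\cZ)$ by the exact sequence
\begin{equation}\label{eq:tangent}
0\to H^{-1}(s^*T_\cZ)\to\tilde s^*T_{Y/\cZ}\to\tilde s^*T_{Y/W}\to H^0(s^*T_\cZ)\to0 .
\end{equation}
Two lifts are compared through $Y\times_\cZ Y'$, so these sheaves are well defined. For an analytification, \eqref{eq:tangent} is the usual presentation of the algebraic tangent complex. Over $X_F$ we will see that a lift exists globally.

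\subsection{Tubular Neighborhoods}
A \emph{pair} $(W,W_0)$ consists of an affinoid $W=\Spa(A,A^+)$ and the Zariski closed subspace defined by a closed ideal $\mathfrak a$, with $A$ and $A/\mathfrak a$ sousperfectoid. The rational subsets $\{|f_1|,\dots,|f_r|\le1\}$ with $f_i\in\mathfrak a$ form a basis of neighborhoods of $W_0$. To \emph{shrink} $W$ is to replace it by one of them. Through the zero section, $(\bb B^n_W,W_0)$ is again a pair. We use three facts.

\begin{enumerate}
\item[(G)] \emph{Germs.} As a diamond, $W_0$ is the limit of its neighborhoods. So quasi-compact separated \'etale spaces over $W_0$, and maps between them, extend uniquely after shrinking \cite[Proposition 11.23]{Ecod}. In particular, given an \'etale map $Q\to P$ and a map $W\to P$, a lift over $W_0$ extends uniquely to a germ. Vector bundles on $W_0$ also extend, by lifting idempotents.

\item[(R)] \emph{Rescaling.} Fix a ring of definition $A^0\subset A^+$, and replace it by the image of $A^0\langle f_1,\dots,f_r\rangle$ when shrinking. Let $\gamma$ be a germ of a map $\bb A^n_W\to\bb A^n_W$ fixing $W_0$, and let the matrix $M$ lift its differential along $W_0$. For any $k$, we can arrange
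\[ \gamma(x)\equiv Mx \mod \pi^kA^0\langle x\rangle . \]
First conjugate by $x\mapsto\pi^Nx$ to make the terms of degree $\ge2$ small. The remaining coefficients of $\gamma-M$ lie in $\mathfrak a$, and become small on shrinking.

\item[(D)] \emph{D\'evissage.} Consider a property of affinoids obtained from $W_0$ by rational localizations and finite \'etale maps, which is stable under pullback. Suppose that it descends along finite Galois covers and along simple Laurent covers $\{|g|\le1\}\cup\{|g|\ge1\}$. If it holds \'etale locally, then it holds for $W_0$. This is the argument of de Jong and van der Put; see \cite[Propositions 2.4.20, 8.2.20]{KL}.
\end{enumerate}

The next lemma is a variant of the tubular neighborhood statements in \cite[\S IV.4.3]{FS}. Its main step is a nonlinear Cartan lemma, whose complex analogue is in \cite{For}.

\begin{lemma}\label{lem:tube}
Let $(W,W_0)$ be a pair, $P$ a smooth space over $W$, $s\in P(W_0)$, and $\tau\colon\cO^n\simeq s^*T_{P/W}$. There is an \'etale map $e$ to $P$ from a neighborhood of $W_0$ in $\bb A^n_W$ which restricts to $s$ and has differential $\tau$. If $P$ is separated, then $e$ is an open immersion on a smaller neighborhood.
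\end{lemma}

We call $e$ a \emph{tube} around $s$. By (G), two tubes around $s$ differ by a unique automorphism of the germ.

\begin{proof}
It suffices to factor $s$ through an \'etale map $U\to P$ with $U$ \'etale over $\bb A^n_W$. Indeed, $s$ and $\tau$ then give a vector and an invertible matrix over $A/\mathfrak a$. After shrinking, these lift to an affine-linear automorphism of $\bb A^n_W$, whose germ lifts to $U$ by (G). In particular tubes exist \'etale locally. We apply (D), using (G) to extend covers of $W_0$ to $W$.

Let $W'\to W$ be Galois with group $G$, and let $e$ be a tube over $W'$. The action of $G$ on $P_{W'}$ induces through $e$ an action on the germ of $\bb A^n_{W'}$. Choose $a\in\cO(W')$ of trace $1$, and put $y=\sum_{g\in G}g^*(ax)$, where $x$ is the vector of coordinates. Then $y$ is invariant, and along $W_0'$ we have $y=0$ and $dy=dx$. So $y$ is an automorphism of the germ. The tube $e\circ y^{-1}$ is equivariant for the standard action, and descends to $W$.

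Let $W=W_1\cup W_2$ be the Laurent cover defined by $g$, with intersection $W_{12}$, and let $e_j$ be a tube over $W_j$. Write $e_1=e_2\circ\gamma$ over $W_{12}$. The images $A_1^0,A_2^0,A_{12}^0$ of $A^0\langle g\rangle$, $A^0\langle g^{-1}\rangle$, $A^0\langle g^{\pm1}\rangle$ are rings of definition, and $A^0_{12}=A^0_1+A^0_2$. The ideal of $W_0\cap W_{12}$ is topologically generated by $\mathfrak a$. So by (R), after rescaling and shrinking $W$ itself, $\gamma\equiv x$ modulo $\pi A_{12}^0\langle x\rangle$.

Automorphisms of the form $x+\pi^mf(x)$ with $m\ge1$ compose additively modulo $\pi^{m+1}$. Successive approximation therefore gives $\gamma=\gamma_2\circ\gamma_1^{-1}$, with $\gamma_j\equiv x$ modulo $\pi A_j^0\langle x\rangle$. The maps $e_j\circ\gamma_j$ glue to an \'etale map $\bb B^n_W\to P$. Over $W_0$ the points $\gamma_j^{-1}(0)$ glue to a lift of $s$. This proves existence.

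Now let $P$ be separated, and let $e$ be defined on a ball $\bb B$. The two maps $\bb B\times_W\bb B\to P$ agree on a closed subset, in which the diagonal is open because $e$ is \'etale. The rest of this subset is closed and disjoint from $W_0$, so it disappears after shrinking. Then $e$ is an \'etale monomorphism, that is, an open immersion.
\end{proof}

\subsection{Charts along a Section}
Let $\cZ$ be a smooth adic Artin stack over $W$ and $s\in\cZ(W_0)$. A \emph{chart} for $s$ is a smooth space $Y$ over a neighborhood of $W_0$, with a smooth map $Y\to\cZ$ and a lift $\tilde s\in Y(W_0)$ of $s$.

\begin{proposition}\label{prop:chart}
A chart exists in each of the following cases.
\begin{enumerate}
\item $(W,W_0)$ is a pair.
\item $W=W_1\cup W_2$ is an open cover, and $W_0$ is an intersection of quasi-compact opens which cuts out pairs on $W_1$, $W_2$ and $W_{12}=W_1\cap W_2$.
\end{enumerate}
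\end{proposition}
\begin{proof}
We first show that, in the situation of (2), charts $Y_j$ over $W_j$ yield a chart over $W$. After multiplying $Y_j$ by a vector bundle, its tangent bundle along the lift is free. By Lemma \ref{lem:tube} we may then take $Y_j$ to be a ball.

Put $R=Y_1\times_\cZ Y_2$, a smooth space over $W_{12}$ with a section over $W_0\cap W_{12}$. Along this section, $T_{R/Y_1}$ and $T_{R/Y_2}$ are both stably isomorphic to $T_{R/W}$. After multiplying $R$ by a vector bundle on $W_{12}$, both are free, say of ranks $a_1$ and $a_2$. Apply Lemma \ref{lem:tube} with base $Y_j|_{W_{12}}$. It identifies the germ of $R$ with that of $(Y_j\times\bb A^{a_j})|_{W_{12}}$, compatibly with the projections to $Y_j$. We obtain an isomorphism over $\cZ$ between neighborhoods of the lifts in $(Y_1\times\bb A^{a_1})|_{W_{12}}$ and $(Y_2\times\bb A^{a_2})|_{W_{12}}$. Gluing along it gives a chart over $W$.

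It remains to prove (1), for which we use (D). Charts exist \'etale locally by definition, and we have just treated Laurent covers. Let $W'\to W$ be Galois and let $Y'$ be a chart over $W'$. Let $Y$ be the Weil restriction of $Y'$ along $\cZ_{W'}\to\cZ$. Then $s$ lifts to $Y$ by adjunction. Moreover $Y_{W'}$ is the fiber product over $\cZ_{W'}$ of the conjugates of $Y'$. So $Y$ is a smooth space and is smooth over $\cZ$.
\end{proof}

\section{Perturbations of Banach--Colmez Spaces}
\subsection{Functions on Annuli}
Fix $S\in\Perf$ and a pseudo-uniformizer $\varpi$. Let $I=[a,b]$, with $0<a<b$ in $\bb Z[1/p]$, and let $T=\Spa(R,R^+)\in\Perf_S$. Consider the annulus
\[ \mc Y_{T,I}=\{|[\varpi^b]|\le|\pi|\le|[\varpi^a]|\ne0\}\subset\Spa W_{\cO_E}(R^+). \]
Put $u=\pi/[\varpi^a]$ and $v=[\varpi^b]/\pi$. Let $\xi_m=u^m$ for $m\ge0$ and $\xi_m=v^{-m}$ for $m<0$.

\begin{lemma}\label{lem:annulus}
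Write $\cO^+=\cO^+(\mc Y_{T,I})$.
\begin{enumerate}
\item Every $x\in\cO^+$ has the form $\sum_{i\ge0}\pi^i\sum_m[r_{im}]\xi_m$, with $r_{im}\in R^+$ and finite inner sums. If $x$ vanishes over a Zariski closed $T_0\subset T$, the $r_{im}$ can be chosen to vanish on $T_0$.
\item For $x\in\cO(\mc Y_{T,I})$, the subfunctor of $T$ on which $x$ lies in $\cO^+$ is a rational subset.
\item For a $v$-cover $T'\to T$ in $\Perf_S$, the higher \v Cech cohomology of $\cO^+(\mc Y_{-,I})$ is killed by $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The finite sums $\sum[r_m]\xi_m$ with $r_m\in R$ are dense. Evaluating the Gauss norms at the two ends of $I$ shows that such a sum is power-bounded, respectively topologically nilpotent, exactly when every $r_m$ is (cf.\ \cite[\S5.1]{KL}). Hence
\[ \cO^\circ/\cO^{\circ\circ}=(R^\circ/R^{\circ\circ})[u,v]/(uv). \]
The subring $(R^+/R^{\circ\circ})[u,v]/(uv)$ is integrally closed, so it equals $\cO^+/\cO^{\circ\circ}$. Thus a finite sum lies in $\cO^+$ if and only if all $r_m$ lie in $R^+$. Approximating modulo $\pi\cO^+$ gives (2), and iterating gives the first part of (1).

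Suppose that $x$ vanishes over $T_0$, with ideal $\mathfrak a$. Write $x\equiv\sum[r_m]\xi_m$ modulo $\pi^N\cO^+$. The $r_m$ restrict to $\varpi^{aN}\cO^+(T_0)$. For large $N$, the open mapping theorem gives $r_m\in\mathfrak a+\varpi^bR^+$. Since $[\varpi^b]=\pi v$, replacing the $r_m$ by the corresponding elements of $\mathfrak a$ changes the sum by an element of $\pi\cO^+$. Iterating finishes (1).

For small $\epsilon>0$ we have $\cO^+/[\varpi^\epsilon]=\bigoplus_m(R^+/\varpi^\epsilon)\xi_m$. Its \v Cech complex is almost exact by \cite[Proposition 8.8]{Ecod}. By completeness, the higher \v Cech cohomology of $\cO^+$ is killed by $[\varpi^\eta]$ for every $\eta>0$, and hence by $\pi$.
\end{proof}

From now on we fix a cover $X_S=V_1\cup V_2$ by annuli $V_j\simeq\mc Y_{S,I_j}$, such that $V_{12}=V_1\cap V_2$ is a disjoint union of two annuli. We also fix a second such cover $V_1'\cup V_2'$, with $I_j'$ contained in the interior of $I_j$. Put
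\[ C^0(T)=\cO^+(V_{1,T})^n\oplus\cO^+(V_{2,T})^n,\qquad C^1(T)=\cO^+(V_{12,T})^n . \]
A matrix $M\in\GL_n(\cO(V_{12}))$ defines a vector bundle $\mc E_M$, with \v Cech differential $\partial x=Mx_1-x_2$.

\begin{definition}
A \emph{$k$-perturbation} of $M$ over $S'\in\Perf_S$ is a vector of power series in $n$ variables
\[ \gamma(x)=Mx+\delta(x),\qquad \delta\in\pi^k\cO^+(V_{12,S'})\langle x\rangle^n . \]
It defines a $v$-sheaf over $S'$,
\[ \cU_\gamma(T)=\{x\in C^0(T):\gamma(x_1)=x_2\}. \]
Let $\cU_\gamma^{(m)}$ be the open subsheaf where $x\in\pi^mC^0$. For large $k$, the Jacobian matrix of $\gamma$ at $x_1$ is invertible, and we write $\mc E_x$ for the resulting bundle on $X_T$.
\end{definition}

When $\delta=0$, the $\cU^{(m)}_\gamma$ are neighborhoods of zero in the Banach--Colmez space $\mc H^0(\mc E_M)$.

Recall that a map is \emph{formally smooth} if lifts over a Zariski closed subspace of an affinoid perfectoid extend to an \'etale neighborhood. Examples are \'etale maps and $\bb D^J_S\to S$ for finite $J$. Formally smooth maps are stable under composition and base change, are universally open, and have sections \'etale locally over their image \cite[\S IV.3]{FS}.

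\begin{theorem}\label{thm:pert}
Given $M$, there is an integer $k$ such that the following holds for every $k$-perturbation $\gamma$ over every $S'\in\Perf_S$.
\begin{enumerate}
\item $\cU_\gamma$ is a spatial diamond, compactifiable and of finite $\mathrm{dim.trg}$ over $S'$.
\item Suppose that $\mc E_M$ is positive. Then $\cU_\gamma\to S'$ is formally smooth. The locus in $\cU_\gamma^{(1)}$ where $\mc E_x$ is positive is cohomologically smooth over $S'$, of $\ell$-dimension $\deg\mc E_x$.
\end{enumerate}
\end{theorem}

\subsection{Representability}\label{subsec:rep}
We prove (1). Choose $c_0$ such that $\pi^{c_0}M^{\pm1}$ has entries in $\cO^+$, and take $k>c_0$. Then $M^{-1}\gamma$ is an automorphism of the unit ball.

The functor $\bb L(T)=\bigl(W_{\cO_E}(R^+)^{\bb Z}\bigr)^{2n}$ is represented by an infinite-dimensional perfectoid ball. The functions $\xi_m$ of $V_j$ tend to zero on $V_j'$. So $(w_m)\mapsto\sum w_m\xi_m$ defines a $W_{\cO_E}(R^+)$-linear map
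\[ \Sigma\colon\bb L(T)\to\cO^+(V'_{1,T})^n\oplus\cO^+(V'_{2,T})^n . \]
By Lemma \ref{lem:annulus}(1), its image contains the restriction of $C^0(T)$.

Let $\widetilde\cU\subset\bb L_{S'}$ be the locus where $x'=\Sigma(w)$ satisfies
\[ \gamma(x'_1)=x'_2\ \text{ on }V'_{12},\qquad \gamma(x'_1)\in(\cO^+)^n\ \text{ on }V'_1\cap V_2,\qquad M^{-1}x'_2\in(\cO^+)^n\ \text{ on }V_1\cap V'_2 . \]
These conditions say exactly that $x'$ extends, necessarily uniquely, to a point of $\cU_\gamma$. By Lemma \ref{lem:annulus}(2), $\widetilde\cU$ is an intersection of rational subsets, hence affinoid perfectoid. The map
\begin{equation}\label{eq:cover}
\widetilde\cU(T)\to\cU_\gamma(T)
\end{equation}
is surjective for every $T$, and its fibers are cosets of the $W_{\cO_E}(R^+)$-module $\ker\Sigma$. In particular $\cU_\gamma$ is quasi-compact.

Let $D_1,D_2,\ldots\subset V_1'$ be the untilts $\pi=[\varpi^c]$, for an infinite sequence of distinct $c\in I_1'\cap\bb Z[1/p]$.

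\begin{lemma}\label{lem:estimate}
For large $k$ the following holds for all $T\in\Perf_S$. If $y\in C^0(T)$ satisfies $\partial y\in\pi^kC^1(T)$, and $y_1$ vanishes on $D_1,\dots,D_k$, then $y\in\pi C^0(T)$.
\end{lemma}
\begin{proof}
Let $Z_k\subset\bb L_S$ be the locus where $\Sigma(w)$ satisfies the same two conditions for the cover $V_1'\cup V_2'$. These loci are pro-constructible and decreasing. On their intersection, $\Sigma(w)$ is a section of $\mc E_M$ with infinitely many zeros on each geometric fiber, so it vanishes. By compactness of the constructible topology, some $Z_k$ lies in the rational subset where $\Sigma(w)$ has entries in $\pi^{c_0+1}\cO^+$.

For such a $k>c_0$, the entries of $y_j$ lie in $\pi^{c_0+1}\cO^+$ on $V'_j$. On $V_1\cap V_2'$ the entries of $y_1=M^{-1}(y_2+\partial y)$ then lie in $\pi\cO^+$. The same holds for $y_2=My_1-\partial y$ on $V_1'\cap V_2$.
\end{proof}

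Let $x,x'\in\cU_\gamma(T)$ agree on $D_1,\dots,D_k$. If $x-x'\in\pi^mC^0$, then
\[ \partial(x-x')=\delta(x_1')-\delta(x_1)\in\pi^{m+k}C^1, \]
so $x-x'\in\pi^{m+1}C^0$ by the lemma. Hence $x=x'$. Evaluation is therefore a quasi-compact injection of $\cU_\gamma$ into the product over $S'$ of the diamonds $(\bb B^n_{D_i})^\diamond$ for $i\le k$. By \cite[Proposition 11.20]{Ecod}, $\cU_\gamma$ is a spatial diamond. It is separated and of finite $\mathrm{dim.trg}$ over $S'$ because that product is.

Its canonical compactification is obtained by replacing $\cO^+$ with $\cO^\circ$ in the definition. By Lemma \ref{lem:annulus}(2), $\cU_\gamma$ is open in it. This proves Theorem \ref{thm:pert}(1).

\subsection{Smoothness}
Now let $\mc E_M$ be positive. The assertions of Theorem \ref{thm:pert}(2) are \'etale local on the base. By \cite[Proposition II.3.4(iii)]{FS}, we may therefore assume that $H^1(X_T,\mc E_M)=0$ for all $T\in\Perf_S$. We need the following form of formal smoothness, which involves no \'etale localization (cf.\ \cite[\S IV.4.3]{FS}).

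\begin{lemma}\label{lem:extend}
For large $k$ the following holds. If $T\in\Perf_{S'}$ and $T_0\subset T$ is Zariski closed, then every point of $\cU_\gamma(T_0)$ extends to a rational neighborhood of $T_0$.
\end{lemma}
\begin{proof}
Let $z$ be the coordinate on $\bb D^1_S$. By the open mapping theorem, there is a $c$ with $\pi^cC^1(\bb D^1_S)\subset\partial C^0(\bb D^1_S)$. Let $\xi\in C^1(S)$ be one of the functions $\xi_m$ on a component of $V_{12}$, placed in one of the $n$ coordinates. Choose $h_\xi(z)\in C^0(\bb D^1_S)$ with $\partial h_\xi(z)=\pi^c[z]\xi$. After subtracting $h_\xi(0)$, we have $h_\xi(0)=0$. Substituting for $z$ the coefficients $r_{im}$ of Lemma \ref{lem:annulus}(1), and summing, gives the following statement for all $T_0\subset T$:
\begin{quote}
every element of $\pi^cC^1(T)$ vanishing over $T_0$ equals $\partial h$ for some $h\in C^0(T)$ vanishing over $T_0$.
\end{quote}

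Take $k>c$. Lift the given point to functions $x=(x_1,x_2)$ over $T$, and put $\epsilon=\gamma(x_1)-x_2$. By Lemma \ref{lem:annulus}(2) we may shrink $T$ so that first $x\in C^0(T)$, and then $\epsilon\in\pi^cC^1(T)$. The error $\epsilon$ vanishes over $T_0$.

If $\epsilon\in\pi^{c+m}C^1$, write $\epsilon=\partial h$ with $h\in\pi^mC^0$ vanishing over $T_0$. The error of $x-h$ is $\delta(x_1-h_1)-\delta(x_1)$, which lies in $\pi^{c+m+1}C^1$ and vanishes over $T_0$. The iteration converges to the required extension.
\end{proof}

Call a qcqs map $g\colon Q'\to Q$ \emph{contractible} if, $v$-locally on $Q$, it has a section $\sigma$ and a homotopy $\bb D^1\times Q'\to Q'$ over $Q$ between the identity and $\sigma g$. Then $\mc F\simeq Rg_*g^*\mc F$ for every \'etale sheaf $\mc F$ of $\Lambda$-modules. Indeed, $Rg_*$ commutes with base change \cite[Proposition 17.6]{Ecod}, and homotopic maps agree on cohomology because pullback along $\bb D^1\times Q'\to Q'$ is fully faithful.

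The next argument is modeled on the proof that a compact absolute neighborhood retract is dominated by a finite complex.

\begin{proposition}\label{prop:ula}
Let $f\colon\cU_\gamma^{(1)}\to S'$ be the projection. For every constructible sheaf $\mc F$, the complex $Rf_!\mc F$ is constructible. In particular, $\Lambda$ is $f$-universally locally acyclic.
\end{proposition}
\begin{proof}
Write $f_Q$ for the structure map of a space $Q$ over $S'$. The canonical compactification $\mc C$ of $\cU_\gamma^{(1)}$ is the locus where $x$ has entries in $\pi\cO^\circ$. It is thus a closed subspace of $\cU_\gamma$. Extend $\mc F$ by zero to $\cU_\gamma$. Then
\[ Rf_!\mc F=Rf_{\mc C*}\mc F=Rf_{\cU_\gamma*}\mc F . \]

Let $T$ be the canonical compactification over $S'$ of the preimage of $\cU_\gamma^{(1)}$ in $\widetilde\cU$. It is affinoid perfectoid and proper over $S'$. By \eqref{eq:cover}, the map $T\to\mc C$ has a section $w_0$ over any affinoid perfectoid. It is contractible through the homotopy $(z,w)\mapsto w_0+[z](w-w_0)$. So $Rf_!\mc F\to Rf_{T*}\mc F$ is an isomorphism.

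Embed $T$ as a Zariski closed subspace of $\bb D^J_{S'}$, with $J=\cO^+(T)$. By Lemma \ref{lem:extend}, $T\to\cU_\gamma$ extends to a map $r\colon B\to\cU_\gamma$ on a rational neighborhood $B$. For a large finite $J_0\subset J$ we have $B=B_0\times\bb D^{J\setminus J_0}$, with $B_0\subset\bb D^{J_0}_{S'}$ rational, and $r^*\mc F$ comes from a constructible sheaf $\mc F_0$ on $B_0$ \cite[Proposition 20.7]{Ecod}. The map $B\to B_0$ is contractible, so $Rf_{B*}r^*\mc F=Rf_{B_0*}\mc F_0$.

By properness, the image of $T$ in the canonical compactification $\ol B_0$ is closed. It lies in the open subset $B_0$. Hence it is contained in a closed constructible subset $Z$ of $\ol B_0$ with $Z\subset B_0$. Let $\mc F_Z$ be the quotient of $\mc F_0$ obtained by restricting to $Z$ and extending by zero. Since $Z$ is closed in $\ol B_0$, we have $Rf_{B_0*}\mc F_Z=Rf_{B_0!}\mc F_Z$. This complex is constructible, because $B_0\to S'$ is quasi-compact and cohomologically smooth \cite[Proposition 23.12]{Ecod}. The isomorphism above now factors as
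\[ Rf_!\mc F\to Rf_{B_0*}\mc F_0\to Rf_{B_0!}\mc F_Z\to Rf_{T*}\mc F . \]
So $Rf_!\mc F$ is a retract of a constructible complex.

The definition of local acyclicity \cite[Definition IV.2.1]{FS} has two conditions. The one on specializations is automatic for $\Lambda$. The other is the constructibility just proved, and our argument applies after any base change.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:pert}]
By Proposition \ref{prop:ula}, $Rf^!\Lambda$ commutes with base change, and $f$ is cohomologically smooth wherever $Rf^!\Lambda$ is invertible \cite[Propositions IV.2.15, IV.2.33]{FS}. Invertibility is $v$-local. So we may assume that $S'$ is strictly totally disconnected and that $f$ has a section $x$ with $\mc E_x$ positive. We must show that $x^*Rf^!\Lambda$ is invertible and lies in degree $-2\deg\mc E_x$. Translating by $x$ gives another $k$-perturbation of $M$, so we may take $x=0$.

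Let $A_m$ be the compactly supported pushforward of $\Lambda$ from $\cU_\gamma^{(m)}$ to $S'$, for $m\ge1$. The zero section is the limit of the $\cU_\gamma^{(m)}$, so by \cite[Proposition 14.9]{Ecod}
\begin{equation}\label{eq:stalk}
x^*Rf^!\mc K=\varinjlim_mR\mc Hom(A_m,\mc K)\qquad\text{for }\mc K\in D^+_{\text{\'et}}(S',\Lambda).
\end{equation}

Define $A_m^{\mathrm{lin}}$ in the same way for the linear part of $\gamma$. The space $\mc H^0(\mc E_x)$ is cohomologically smooth of $\ell$-dimension $\deg\mc E_x$ (\cite[Proposition II.3.5]{FS}, \cite[\S3.2]{Ham}). By \eqref{eq:stalk} and the Yoneda lemma, the pro-object $(A_m^{\mathrm{lin}})$ is isomorphic to an invertible object $L$ in degree $2\deg\mc E_x$. So there are $m,h\ge1$ such that, in the diagram
\[ A^{\mathrm{lin}}_{m+2h}\to A^{\mathrm{lin}}_{m+h}\to A^{\mathrm{lin}}_m, \]
the second map factors through $L$ and the composite is nonzero on every stalk.

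Now consider the base $S'\times\underline{\bb N\cup\{\infty\}}$, and the $\cO_E$-valued function $t$ with $t(i)=\pi^i$ and $t(\infty)=0$. Since $\gamma(0)=0$, the series $\Gamma(y)=t^{-1}\gamma(ty)$ is a well-defined $k$-perturbation of $M$ over this base. The fiber of $\cU_\Gamma^{(m)}$ at $i$ is $\cU_\gamma^{(m+i)}$, and its fiber at $\infty$ is the linear model.

By Proposition \ref{prop:ula}, the analogous three-term diagram for $\Gamma$ consists of constructible complexes. It is therefore constant near $\infty$ \cite[Proposition 20.15]{Ecod}. Thus, for all large $i$, the map $A_{i+h}\to A_i$ factors through $L$, and $A_{i+2h}\to A_i$ is nonzero on every stalk. In the tower
\[ \cdots\to A_{i+2h}\to L\to A_{i+h}\to L\to A_i, \]
the maps $L\to L$ are then nonzero on every stalk, and hence are isomorphisms. By \eqref{eq:stalk}, $x^*Rf^!\Lambda\simeq L^{-1}$.
\end{proof}

\section{The Jacobian Criterion}
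We will spread out from a point by a device from \cite[\S9]{Ecod} and \cite[\S IV.3]{FS}. Embed $T\in\Perf_S$ as a Zariski closed subspace of some $\bb D^J_S$, and let $B$ run through its rational neighborhoods. By Lemma \ref{lem:annulus}(1), $(V_{j,B},V_{j,T})$ is a pair. By compactness, the $V_{j,B}$ are cofinal among the neighborhoods of $V_{j,T}$. The same holds for $V_{12}$. We return to finite dimensions as follows.

\begin{enumerate}
\item[(F)] Let $O\subset T\times_SB$ be an open neighborhood of the graph of $T\to B$. For all large finite $J_0\subset J$, we have $B=B_0\times\bb D^{J\setminus J_0}$, and $O$ contains the graph of $T\to B_0\times\{0\}\subset B$.
\end{enumerate}
Indeed, a quasi-compact open neighborhood of the graph involves only finitely many coordinates.

Over a geometric point, $\cO(V_j)$ is a principal ideal domain \cite[Corollary II.1.12]{FS}. Vector bundles on $V_j$ are therefore free there. By approximating a basis, they are free \'etale locally on any base.

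\subsection{Sections of Smooth Spaces}
The fibers of our atlas will be spaces of sections of separated smooth spaces, so we treat these first.

\begin{lemma}\label{lem:sheaf}
Let $V\to X_T$ be \'etale. Let $P$ be a smooth space over $V$, or an Isom sheaf over $V$ of a smooth adic Artin stack. Then $T'\mapsto P(V_{T'})$ is a $v$-sheaf on $\Perf_T$.
\end{lemma}
\begin{proof}
For a $v$-cover $T'\to T$, the map $V_{T'}\to V$ becomes a $v$-cover of perfectoid spaces over a perfectoid field containing $E$ as a topological direct summand. So functions descend, as in \cite[Proposition II.2.1]{FS}. Open subsets descend as well, which proves the claim for adic spaces $P$.

For a smooth space, choose an \'etale surjection $U\to P$ from an adic space. Its pullback along a section over $V_{T'}$ with descent datum descends to an \'etale cover of $V$. The claim then follows from the cases of $U$ and $U\times_PU$.

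Finally, if $U\to\cZ$ is an atlas and $a,b\in\cZ(V)$, then $\mathrm{Isom}(a,b)$ is \'etale locally a fiber of the map of smooth spaces $U\times_{\cZ,b}V\to U_V$.
\end{proof}

\begin{proposition}\label{prop:spaces}
Let $P$ be a separated smooth space over $X_S$. Then $\cM_P$ is a locally spatial diamond, separated over $S$. The map $\cM_P^{\sm}\to S$ is cohomologically smooth of $\ell$-dimension $\deg s^*T_{P/X_S}$ at $s$, and has sections \'etale locally over its open image.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:sheaf}, $\cM_P$ is a $v$-sheaf. It is separated because $P$ is separated and the maps $|X_T|\to|T|$ are open and closed \cite[\S II.1]{FS}.

\emph{Step 1: local models.} Let $s\colon T\to\cM_P$ be a geometric point, and embed $T\subset B\subset\bb D^J_S$. By Lemma \ref{lem:tube}, there are tubes $e_j$ around $s$ over $V_{j,B}$ which are open immersions. Write $e_1=e_2\circ\gamma$, and let $M$ be the linear part of $\gamma$. If $s$ lies in $\cM_P^{\sm}$, shrink $B$ so that $\mc E_M$ is positive. Let $k$ be given by Theorem \ref{thm:pert} over the base $B$. By (R), after rescaling and shrinking $B$, the series $\gamma$ is a $k$-perturbation of $M$.

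Now $\cU_\gamma\subset\cM_P\times_SB$ is the subfunctor of sections which map $V_j$ into $e_j(\bb B^n)$ for $j=1,2$. It is open: by quasi-compactness, such an inclusion spreads from a geometric point of a test space to a neighborhood. By (F), the restriction $\cU$ of $\cU_\gamma^{(1)}$ to a suitable $B_0\times\{0\}$ still has $s$ in its image.

Since $\cU$ is open in $\cM_P\times_SB_0$, the map $\cU\to\cM_P$ is separated, representable in locally spatial diamonds, cohomologically smooth and formally smooth. Let $\cM_0\subset\cM_P$ be its open image. These opens cover $\cM_P$, and only a set of them occurs.

\emph{Step 2: $\cM_0$ is a spatial diamond.} It is qcqs, and the images of quasi-compact opens of $\cU$ form a basis of quasi-compact opens. It remains to see that it is a diamond.

The functor $T\mapsto P(D_{i,T})$ is a $v$-sheaf by the proof of Lemma \ref{lem:sheaf}. It is separated and has an \'etale cover by a locally spatial diamond, so it is a diamond. Evaluation maps $\cM_0$ into a quasi-compact open $Q_i$ of it. The product of all the $Q_i$ over $S$ is a diamond, and so is any sub-$v$-sheaf of this product \cite[Lemma 11.22, Proposition 11.10]{Ecod}.

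It thus suffices to show that two sections over $X_F$ which agree on all $D_i$ are equal. Their equalizer is closed. A tube around one of them shows that it is locally the zero locus of finitely many functions. So it is either finite or all of $X_F$.

\emph{Step 3: $\cM_0\to S$ is compactifiable.} Let $T'$ be strictly totally disconnected, with a map to the canonical compactification $\ol\cM_0$. The preimage $T''\subset T'$ of $\cM_0$ is pro-constructible and generalizing, and contains all points of rank one. It is therefore strictly totally disconnected, with the same ring of functions. So $T''\to\cM_0$ lifts to $\cU$, and the lift extends to $T'\to\ol\cU$. The preimage of $\cU$ under this map equals $T''$, and it is open by Theorem \ref{thm:pert}(1).

\emph{Step 4: smoothness.} Let $s$ lie in $\cM_P^{\sm}$. By Theorem \ref{thm:pert}(2), the preimage of $\cM_P^{\sm}$ in $\cU$ is formally smooth and cohomologically smooth over $B_0$, hence over $S$. This gives the \'etale local sections. For compactifiable maps of locally spatial diamonds, cohomological smoothness descends along cohomologically smooth surjections of the source \cite[Proposition 23.13]{Ecod}. So $\cM_0\cap\cM_P^{\sm}$ is cohomologically smooth over $S$. The dimension of $B_0$ cancels, leaving $\deg s^*T_{P/X_S}$.
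\end{proof}

\subsection{Proof of the Main Theorem}
Let $\cZ$ be a smooth adic Artin stack over $X_S$, and put $\cM=\cM_\cZ$. Consider the following data:
\begin{itemize}
\item a rational subset $B_0$ of a finite-dimensional ball $\bb D^{J_0}_S$;
\item a quasi-compact separated smooth adic space $Y$ over $X_{B_0}$;
\item a smooth map $Y\to\cZ\times_{X_S}X_{B_0}$.
\end{itemize}
Let $\cM_Y^+\subset\cM_Y$ be the open locus where the pullback of $T_{Y/\cZ}$ is positive. Let $\mc A$ be the disjoint union of the $\cM_Y^+$ over all isomorphism classes of such data. It is a locally spatial diamond by Proposition \ref{prop:spaces}. For $T\to\cM$ we have
\begin{equation}\label{eq:fiber}
\cM_Y^+\times_\cM T=\cM_P^{\sm},\qquad P=Y\times_{\cZ_{B_0}}X_{T\times_SB_0},
\end{equation}
where $P$ is a separated smooth space over $X_{T\times_SB_0}$.

\begin{proposition}\label{prop:atlas}
For every $T\to\cM$, the map $\mc A\times_\cM T\to T$ is a separated, cohomologically smooth map of locally spatial diamonds, and it has a section over an \'etale cover of $T$.
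\end{proposition}
\begin{proof}
By \eqref{eq:fiber} and Proposition \ref{prop:spaces}, only surjectivity is left to prove. Let $s\in\cZ(X_T)$ with $T$ a geometric point, and embed $T\subset B\subset\bb D^J_S$. Proposition \ref{prop:chart}(2) gives a chart $(Y,\tilde s)$ over $X_B$.

Any such chart can be replaced by a quasi-compact separated adic space. To see this, choose tubes $e_j$ over $V_{j,B}$ with $e_1=e_2\circ\gamma$. Rescale and shrink so that $\gamma$ is an open immersion on the whole unit ball, and glue the two unit balls along $\gamma$. The gluing relation $\gamma(x_1)=x_2$ is closed, so the result is separated.

We now make $K=\tilde s^*T_{Y/\cZ}$ positive. Since $K^\vee(m)$ is globally generated for large $m$ \cite[Theorem II.2.6]{FS}, $K$ is a subbundle of a positive bundle $K'$. Choose splittings $K'|_{V_j}\simeq K\oplus\cO^r$. The transition map has the form $(\kappa,w)\mapsto(\kappa+\alpha w,\beta w)$. Trivialize $T_{Y/\cZ}$ on a tube $U\subset Y$ over $V_{12,B}$, and lift the matrices $\alpha$ and $\beta$ to $V_{12,B}$.

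Apply Lemma \ref{lem:tube} to the pair $(U,U)$, the smooth space $U\times_\cZ Y\to U$ and its diagonal section. We get a map $(y,\kappa)\mapsto y\dotplus\kappa$ to $Y$, defined for small $\kappa\in T_{Y/\cZ}$. It comes with an isomorphism between the images of $y$ and $y\dotplus\kappa$ in $\cZ$. At $\kappa=0$ both the map and this isomorphism are the identity, and the derivative in $\kappa$ is the identity of $T_{Y/\cZ}$.

Glue $Y|_{V_1}\times\bb A^r$ to $Y|_{V_2}\times\bb A^r$ near $(\tilde s,0)$ by
\[ (y,w)\mapsto(y\dotplus\alpha w,\ \beta w). \]
This is an isomorphism of germs over $\cZ$, so we obtain a new chart. On the fiber over $s$, the differential of the gluing map is $(\kappa,w)\mapsto(\kappa+\alpha w,\beta w)$. The relative tangent bundle of the new chart is therefore $K'$. We make this chart separated as above, and call it $Y$.

Put $P=Y\times_{\cZ_B}X_{T\times_SB}$. By Proposition \ref{prop:spaces}, the image of $\cM_P^{\sm}$ in $T\times_SB$ is open, and it contains the graph of $T\to B$. By (F), the restriction of $Y$ to a suitable $B_0\times\{0\}$ is one of our data and has $s$ in the image of $\cM_Y^+$.
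\end{proof}

\begin{proposition}\label{prop:descent}
$\cM$ is a $v$-stack.
\end{proposition}
\begin{proof}
Morphisms descend by Lemma \ref{lem:sheaf}. Let $T'\to T$ be a $v$-cover, and let $s'\in\cZ(X_{T'})$ carry a descent datum. We may assume $S=T$, and all products below are over $T$. Effectivity is local on $X_T$ and \'etale local on $T$, and we may refine $T'$.

For each datum $(B_0,Y)$, the image of $\cM_Y^+\times_\cM T'$ in $T'\times B_0$ is open. By the descent datum, it is the preimage of an open subset of $B_0$. These open subsets jointly surject onto $T$ by Proposition \ref{prop:atlas}. Pull back $Y$ along an \'etale local section of one of them, and refine $T'$. We obtain a smooth map $Y\to\cZ$ over $X_T$ and a lift $\sigma\in Y(X_{T'})$ of $s'$. Fix $V=V_1$ or $V_2$. We may also assume that $\sigma^*T_{Y/\cZ}$ has a frame $\tau$ on $V_{T'}$.

The smooth space $P=Y\times_\cZ V_{T'}$ inherits a descent datum, and it suffices to find a section of $P$ compatible with it. Indeed, the image of such a section in $Y$ descends by Lemma \ref{lem:sheaf}, and gives the required object of $\cZ(V_T)$.

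Embed $T'\subset B\subset\bb D^J_T$. Over $T'\times T'$, the descent datum turns $p_2^*(\sigma,\tau)$ into a framed section of $p_1^*P$. Lemma \ref{lem:tube} gives a tube $e$ around it over $V_{T'\times B}$. Over $T'\times T'\times B$ we have two pullbacks $e^1,e^2$ of $e$, whose targets are identified by the descent datum. By the cocycle condition, they have the same center and frame $p_3^*(\sigma,\tau)$ over $T'\times T'\times T'$. So $e^1=e^2\circ\theta$ for a unique germ $\theta$, and $\theta$ is a cocycle. By (R), after rescaling and shrinking $B$, these identities hold on the unit ball and $\theta\equiv\mathrm{id}$ modulo $\pi^2$.

We solve $\theta(x^1)=x^2$ for $x\in\cO^+(V_{T'\times B})^n$. Let $d$ be the \v Cech differential of the cover $T'\times B\to B$, so that $dx=x^2-x^1$. Suppose that $\epsilon=\theta(x^1)-x^2$ is divisible by $\pi^m$ with $m\ge2$, as is the case for $x=0$. The cocycle identity for $\theta$ shows that $d\epsilon$ is divisible by $\pi^{m+2}$. Applying Lemma \ref{lem:annulus}(3) in degrees $2$ and $1$, we get
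\[ \epsilon=dh+\epsilon',\qquad \pi^{m-1}\mid h,\quad \pi^{m+1}\mid\epsilon' . \]
The error of $x+h$ is then divisible by $\pi^{m+1}$, so the iteration converges.

For the limit $x$, the section $e(x)$ is compatible with the descent datum. Since $B$ contains $T'$, the map $B\to T$ is surjective. Pulling back along one of its \'etale local sections finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the last two propositions, $\cM$ is a small $v$-stack, and $\mc A\to\cM$ is a separated, cohomologically smooth surjection. The pullback of the diagonal $\cM\to\cM\times_S\cM$ to $\mc A\times_S\mc A$ is a separated map of locally spatial diamonds. The map $\mc A\to\cM$ is surjective for the \'etale topology, so the diagonal is representable in locally spatial diamonds by \cite[Proposition 13.4]{Ecod}. Hence $\cM$ is an Artin $v$-stack.

We conclude as in \cite[Lemma 4.5]{Ham}. Let $\tilde s$ be a geometric point of $\cM_Y^+$ over $s$, and put $K=\tilde s^*T_{Y/\cZ}$ and $N=\tilde s^*T_{Y/X_{B_0}}$. Positive coherent sheaves are closed under quotients and extensions, and $K$ is positive. By \eqref{eq:tangent}, $N$ is positive if and only if $H^0(s^*T_\cZ)$ is.

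So the preimage of $\cM^{\sm}$ in $\cM_Y^+$ is the open subspace $\cM_Y^+\cap\cM_Y^{\sm}$, and $\cM^{\sm}$ is open. By Proposition \ref{prop:spaces} this preimage is cohomologically smooth over $S$, so $\cM^{\sm}$ is too. At $\tilde s$ the preimage has $\ell$-dimension $\deg N+|J_0|$ over $S$. By \eqref{eq:fiber} it has $\ell$-dimension $\deg K+|J_0|$ over $\cM$. The difference is $\chi(s)$ by \eqref{eq:tangent}.
\end{proof}

\subsection{Applications}
For reductive groups over $E$ the next statement is \cite[Theorem IV.1.19]{FS}. For linear algebraic groups see \cite{Ham} and \cite[Proposition 2.3]{Wu}.

\begin{corollary}\label{cor:bun}
Let $\mc G$ be a group object in separated smooth spaces over $X_S$. The stack $\mathrm{Bun}_{\mc G}$ of \'etale $\mc G$-torsors on the curves $X_T$ is an Artin $v$-stack, cohomologically smooth over $S$. At a torsor $\mc P$ its $\ell$-dimension is $-\deg(\mc P\times^{\mc G}\Lie\mc G)$.
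\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to $B\mc G$. Here $H^0=0$ and $H^{-1}=\mc P\times^{\mc G}\Lie\mc G$.
\end{proof}

This applies to all smooth rigid analytic groups over $E$, and to non-constant groups such as N\'eron models.

\begin{corollary}
Let $\cZ$ be a smooth adic Artin stack over $X_S$ with an open substack of the form $B\mc G$. A section over a geometric point which meets this substack has a neighborhood in $\cM_\cZ$ that is cohomologically smooth over $S$.
\end{corollary}
\begin{proof}
The coherent sheaf $H^0(s^*T_\cZ)$ vanishes on a nonempty open subset of $X_F$. It is therefore torsion, and so positive.
\end{proof}

An example is the stack of prestable curves of genus zero, with its open substack $B\mathrm{PGL}_2$.

\section{Comparison with the Algebraic Curve}
\subsection{Algebraization}
Theorem \ref{thm:alg}(1) follows from Theorem \ref{thm:main} and the next proposition. The use of Tannaka duality for such statements goes back to Lurie \cite{Lur}; see \cite{Wan} for analytic mapping stacks.

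\begin{proposition}\label{prop:gaga}
Let $\cZ$ be an Artin stack over $X_S^{\alg}$ with quasi-affine diagonal. Then $\cZ(X_T^{\alg})\to\cZ^{\an}(X_T)$ is an equivalence for every $T\in\Perf_S$.
\end{proposition}
\begin{proof}
Both curves are quasi-compact, so we may assume that $\cZ$ is. By noetherian approximation \cite[Appendix B]{Ryd}, $\cZ$ is the base change of a noetherian stack with quasi-affine diagonal over a noetherian scheme. It thus suffices to compare maps from the two curves to a noetherian stack $\cZ_0$ with quasi-affine diagonal.

Write $\mathsf P(Q)$ for the $\infty$-category of connective pseudocoherent complexes on $Q$. By \cite[Theorem 1.4 and \S5]{BHL}, maps from a scheme $Q$ to $\cZ_0$ are the same as symmetric monoidal functors $\mathsf P(\cZ_0)\to\mathsf P(Q)$ preserving finite colimits. The functor $\Spa(A,A^+)\mapsto\mathsf P(\Spec A)$ satisfies analytic descent \cite[Theorem 1.4]{And} and finite \'etale descent. Hence $\cZ_0(A)$ satisfies both, and so \'etale descent by the d\'evissage in (D). With $A_\bullet=\cO(V_{\bullet,T})$, it remains to prove that
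\[ \mathsf P(X_T^{\alg})\to\mathsf P(\Spec A_1)\times_{\mathsf P(\Spec A_{12})}\mathsf P(\Spec A_2) \]
is an equivalence.

On either side, every object $K$ receives a map from a vector bundle which is surjective on $H^0$. On the left this follows from ampleness. On the right, choose $f_j\colon A_j^{n_j}\to K|_{V_j}$ surjective on $H^0$. Over $A_{12}$ each $f_j$ factors through the other. So $(f_1,0)$ and $(0,f_2)$ each differ from $(f_1,f_2)$ by an elementary automorphism of $A_{12}^{n_1+n_2}$. We glue along the resulting automorphism.

By iteration, $K$ is the colimit of a sequence $0=K_{-1}\to K_0\to K_1\to\cdots$ in which the cone of $K_{i-1}\to K_i$ is a vector bundle in degree $-i$. Global sections have finite cohomological dimension on both sides, so $\Map(K,K')=\varprojlim_i\varinjlim_j\Map(K_i,K'_j)$. The two curves have the same vector bundles, with the same cohomology \cite[Proposition II.2.7]{FS}. Hence the functor is fully faithful. It follows that every such sequence on the right comes from the left, which gives essential surjectivity.
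\end{proof}

\subsection{A Counterexample}
Over a classical curve, Hom stacks into stacks with non-affine stabilizers can fail to be algebraic \cite{HR}. We show that a similar failure occurs here.

Let $E=\bb Q_p$ and $S=\Spa(F,\cO_F)$. Choose $b\in H^0(X_F,\cO(6))$ with six simple zeros. Let $\mc G$ be the smooth locus of the Weierstrass fibration $y^2=x^3+b$ over $X_F^{\alg}$, so that $\Lie\mc G=\cO(-1)$. By Corollary \ref{cor:bun}, $\cM=\mathrm{Bun}_{\mc G^{\an}}$ is cohomologically smooth of $\ell$-dimension $1$. The criterion would predict the same for $\mc N=\cM^{\alg}_{B\mc G}$, so the following proves Theorem \ref{thm:alg}(2).

\begin{proposition}
$\mc N$ is not an Artin $v$-stack cohomologically smooth over $S$ of $\ell$-dimension $1$.
\end{proposition}
\begin{proof}
The fibration is regular with irreducible fibers, so $\mc G$ is the N\'eron model of its generic fiber \cite[\S1.5]{BLR}. The same holds over any algebraically closed extension $F'$ of $F$. By the N\'eron property, $H^1(X_{F'}^{\alg},\mc G)$ injects into the Galois cohomology of the generic fiber. So every geometric point of $\mc N$ is torsion. Also $\mc N\to\cM$ is fully faithful, by Proposition \ref{prop:gaga} applied to Isom spaces.

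Suppose that the proposition is false. We first show that $\mc N$ contains all geometric points of a nonempty open substack $O\subset\cM$. Choose cohomologically smooth charts $U_0\to\mc N$ and $Q\to\cM$, separated over $S$. Let $U$ be a nonempty quasi-compact open of $U_0\times_\cM Q$ which has pure $\ell$-dimension $e$ over the subsheaf $\mc N\times_\cM Q$ of $Q$. Let $h\colon U\to Q$ be the projection. Since $\mc N$ and $\cM$ have the same dimension, $Rh^!\Lambda$ is invertible and lies in degree $-2e$.

The stalks of $Rh_!Rh^!\Lambda$ vanish outside $h(U)$. Over a geometric point of $h(U)$, the base change of $h$ is cohomologically smooth of $\ell$-dimension $e$, so the stalk lies in degrees $\le0$. The counit $Rh_!Rh^!\Lambda\to\Lambda$ is nonzero, hence nonzero on $H^0$. Its image is a subsheaf of $\Lambda$, whose support is a nonempty open subset of $h(U)$. Let $O$ be the image of this subset in $\cM$. After enlarging $F$ and translating, $O$ contains the trivial torsor.

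We now find a point of $O$ which is not torsion. Let $C$ be an untilt of $F$ over $\bb Q_p$. Let $C'$ be the completed algebraic closure of $C(z)$ for the Gauss norm, and let $F'$ be its tilt. The sequence $0\to\cO(-1)\to\cO\to C'\to0$ gives
\[ H^1(X_{F'},\Lie\mc G)=C'/\bb Q_p . \]
Let $c$ be a cocycle on $V_{12,F'}$ representing $z$. The exponential identifies neighborhoods of the zero sections of $\Lie\mc G$ and $\mc G^{\an}$. The torsors with cocycles $\exp(p^kc)$, for $k_0\le k\le\infty$, form a family which is trivial at $k=\infty$. For large $k$ they therefore lie in $O$ and are torsion. So there are $k$ and $n\ge1$ with
\[ \exp(np^kc)=a_1-a_2,\qquad a_j\in\mc G^{\an}(V_{j,F'}). \]

By Krasner's lemma, the translations $z\mapsto z+\epsilon$, for small $\epsilon\in C\setminus\bb Q_p$, extend to automorphisms $\sigma$ of $C'$ which are arbitrarily close to the identity on any given finite set. The points $(\mathrm{id},\sigma)$ thus enter every neighborhood of the diagonal in $\Spa F'\times_S\Spa F'$. The difference of the two pullbacks of $a_j$ vanishes on this diagonal. So we can choose $\sigma$ such that both sections $\sigma^*a_j-a_j$ lie in the domain of the logarithm. Taking logarithms shows that $np^k(\sigma^*c-c)$ is a coboundary. Hence $\epsilon\in\bb Q_p$, a contradiction.
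\end{proof}

\end{document}
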